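\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[a4paper,margin=2.6cm]{geometry}

\title{Ruled valuations and integral duality for motivic spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmi}{Theorem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{num}[thm]{}
\numberwithin{equation}{thm}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\uHom}{\underline{Hom}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\dv}{div}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\E}{\mathbb E}
\newcommand{\un}{\mathbf 1}
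\newcommand{\PP}{\mathbf P}
\newcommand{\m}{\mathfrak m}

\begin{document}

\begin{abstract}
Over a perfect field of characteristic $p$, the duality and finiteness theorems of motivic homotopy theory are known after inverting $p$, or assuming resolution of singularities. We show that, with integer coefficients and for every $p$, they follow from a condition on individual valuations. The condition asks that a valuation become unramified over a ruled field after an extension of local degree prime to $p$. It is implied by local uniformization, so that the patching problem plays no role for motivic duality. We verify the condition in dimension $d$ when $p>2^{d-1}(d+4)\,d!$, and when $p>(d+3)\,d!$ if the field is algebraically closed. The condition remains unproved for small $p$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about duality for motivic spectra at the characteristic of the base field. In topology, a finite complex has a Spanier--Whitehead dual, and direct images of constructible sheaves along simplicial maps are constructible. These facts are what make the Leray spectral sequence a tool for finite computations.

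\medskip
Asok, D\'eglise and Nagel \cite{ADN} construct a Leray spectral sequence in motivic homotopy theory. For a morphism $f:X\to B$ over a field $k$ and a spectrum $\E\in\SH(k)$, it arises from a filtration of $f_*a^!\E$, where $a:X\to\Spec k$ is the structural morphism. When $k$ has characteristic $p>0$, they invert $p$ throughout, in order to have a substitute for resolution of singularities. The restriction is shared by most of the subject. With integer coefficients, the following basic questions have no general answer. Is the suspension spectrum of a smooth variety dualizable? Does $f_*$ preserve constructible objects? Is $\omega_X=a^!\un$ a dualizing object?

\medskip
Resolution of singularities gives positive answers, by work of Riou \cite{Rio} and Ayoub \cite{Ayo}. After inverting $p$, Gabber's alterations do the same; see Kelly \cite{Kel}, Riou \cite[Appendix B]{LYZ}, Bondarko--D\'eglise \cite{BD}, Elmanto--Khan \cite{EK} and Jin--Yang \cite{JY}. These arguments all need a smooth variety which is \emph{proper} over the given one. Zariski's approach to resolution has two steps: one uniformizes each valuation, and then one patches the local models. In characteristic $p$ and dimension at least four, the second step is a problem of its own. We show that motivic duality does not need it, and needs only a part of the first.

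\medskip
Let $V$ be a valuation ring of a function field $K/k$. We call $V$ \emph{locally ruled} if some finite separable extension of $(K,V)$, of local degree prime to $p$, is unramified over a purely transcendental extension $K_1(u)$ of a subfield $K_1$ which carries all the residual transcendence (Definition \ref{df:ruled}). Nothing is asked of the singularities of the models of $K_1$. A nontrivial valuation is locally ruled as soon as it has a regular center of maximal dimension on a single model.

\begin{thmi}[see Theorems \ref{thm:main} and \ref{thm:duality}, Corollary \ref{cor:six}]\label{i:main}
Let $k$ be a perfect field of characteristic $p>0$. Assume that every nontrivial valuation of a function field of transcendence degree at most $d$ over $k$ is locally ruled. Then the following hold with integer coefficients.
\begin{itemize}
\item[i)] For every smooth $k$-scheme $U$ of dimension at most $d$, the spectrum $\Sigma^\infty U_+$ is dualizable in $\SH(k)$.
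\item[ii)] For every morphism of $k$-schemes $f:X\to B$ with $\dim X\le d$, the object $f_*\omega_X$ is constructible, the object $f_!\un_X$ satisfies Verdier biduality, and $f_*a^!\E\simeq f_*\omega_X\otimes\E_B$ for all $\E\in\SH(k)$.
\end{itemize}
If the assumption holds for all $d$, for instance if local uniformization holds over $k$, then every constructible object of $\SH(k)$ is dualizable, the six operations preserve constructible objects, and Grothendieck--Verdier duality holds on every $k$-scheme.
\end{thmi}

The proof attaches to each variety $X$ an object $C_X$ which measures the failure of the K\"unneth formula for $\omega_X$. Consider a counterexample of minimal dimension, and a point of maximal dimension where $C_X$ has a nonzero stalk. On any modification of $X$, this stalk splits as the \emph{direct sum} of the stalks above it. A nonzero section therefore survives along a valuation, and that valuation has a bad center on every model, whether or not the model dominates $X$. One may then replace the function field by any other with the same henselization.

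\medskip
The hypothesis can be checked by counting intersection numbers when $p$ is large.

\begin{thmi}[see Theorem \ref{thm:large}]\label{i:large}
The assumption of Theorem \ref{i:main} holds if $p>2^{d-1}(d+4)\,d!$. If $k$ is algebraically closed, it holds for $p>(d+3)\,d!$.
\end{thmi}

We do not prove the assumption for all $p$, so the three questions above are reduced here to valuation theory and not settled in general. A recent report \cite{JS} sketches a proof of resolution when $p$ is large with respect to $d$. That statement implies the conclusions i) and ii) for large $p$. Our proof of Theorem \ref{i:large} does not use it, and we have not compared the two bounds. Theorem \ref{i:main} has no restriction on $p$. We neither use nor assess proposed proofs of resolution in all characteristics, such as \cite{Tia}.

Several of our ideas have well-known sources. Confining a defect to isolated points and detecting it globally is Deligne's method in \cite{Del}. That uniformization in a suitable local sense can give finiteness theorems is due to Gabber \cite{ILO}, for \'etale sheaves. The transfer argument of Lemma \ref{lm:transfer} is Riou's \cite[Appendix B]{LYZ}. The proof of Theorem \ref{i:large} combines Albanese's method of repeated projection, used by Abhyankar for threefolds \cite{Abh} (see also \cite{Kol}), with Jung's analysis of a branch locus. Local ruledness is a relaxation of the elimination of ramification studied by Knaf and Kuhlmann \cite{KK}.

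\medskip
Section \ref{sec:defect} introduces the K\"unneth defect. Section \ref{sec:val} localizes it at a valuation and contains the main argument. Section \ref{sec:large}, which involves no homotopy theory, proves Theorem \ref{i:large}. Section \ref{sec:app} deduces duality and finiteness.

\section*{Notations and conventions}

\noindent\textbf{Geometry}. The field $k$ is perfect of characteristic $p>0$. A $k$-scheme is separated and of finite type, and a variety is an integral $k$-scheme. For a point $x$, we write $\delta(x)$ for the transcendence degree of $\kappa(x)$ over $k$. A function field is a finitely generated extension of $k$.

\medskip
\noindent\textbf{Valuations}. Valuations are trivial on $k$. For a valued field $(K,V)$, we let $\delta(V)$ be the transcendence degree of the residue field $\kappa(V)$. We write $K^h\subset K^u\subset K^t$ for the henselization and the maximal unramified and tame extensions. The \emph{local degree} of a finite extension $K'/K$ of valued fields is $[K'^h:K^h]$. We use the following facts; see \cite[\S\S 2.2--2.3]{Tem}.
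\begin{enumerate}
\item[(V1)] A finite extension $(K',V')$ is unramified if and only if $V'$ is a localization of an \'etale $V$-algebra. It lies in $K^h$ if and only if, in addition, $\kappa(V')=\kappa(V)$.
\item[(V2)] A finite extension of $K^u$ lies in $K^t$ if and only if its degree is prime to $p$. The absolute Galois group of $K^t$ is a pro-$p$ group.
\item[(V3)] If the values of $\pi_1,\dots,\pi_s\in K^\times$ form a rational basis of the value group, then $K^t$ is generated over $K^u$ by the roots of the $\pi_i$ of order prime to $p$.
\end{enumerate}

\noindent\textbf{Motivic stable homotopy}. We use the six operations on the stable $\infty$-categories $\SH(-)$, with no prime inverted \cite{Ayo,CD}. These categories are compactly generated, and constructible means compact. By localization and continuity, an object whose pullbacks to all points vanish is zero, and direct images commute with direct sums and with passage to local rings \cite[\S 4.3]{CD}. For a $k$-scheme $a:X\to\Spec k$ we put $\omega_X=a^!\un$. A morphism $f$ and its product $f\times Z$ with a fixed $k$-scheme $Z$ are denoted by the same letter.

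\section{The K\"unneth defect}\label{sec:defect}

This section sets up the object whose vanishing we want. Section \ref{ss:suave} defines it and records its behavior under modifications. Section \ref{ss:transfer} treats alterations.

\subsection{Suave schemes}\label{ss:suave}

\begin{num}
Let $X,Z$ be $k$-schemes, $q:X\times Z\to Z$ the projection, and $\E\in\SH(Z)$. The map $q_!(\omega_X\boxtimes\E)\simeq a_!\omega_X\boxtimes\E\to\E$ has an adjoint
\[
\gamma_X:\omega_X\boxtimes\E\longrightarrow q^!\E .
\]
\end{num}

\begin{df}
The \emph{K\"unneth defect} of $X$ is $C_X=\cofib(\gamma_X)\in\SH(X\times Z)$. Following \cite{HM}, we say that $X$ is \emph{suave} if $C_X=0$ for all $(Z,\E)$. We write $(\mathrm S_d)$ for the assertion that every $k$-scheme of dimension at most $d$ is suave.
\end{df}

\begin{num}\label{num:basic}
The defect depends only on $X_{\mathrm{red}}$. If $f:X'\to X$ is smooth, then $f^!$ is a twist of $f^*$, so that $C_{X'}\simeq f^!C_X$. Thus a scheme which is smooth over a suave scheme is suave, and the defect commutes with \'etale pullback. As $k$ is perfect, $(\mathrm S_0)$ holds.

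If $\pi:X'\to X$ is proper, the counit $\pi_*\pi^!\to\mathrm{id}$ induces a map $\mathrm{tr}_\pi:\pi_*C_{X'}\to C_X$. These maps are compatible with composition.

Let $j:U\to X$ be an open immersion with closed complement $i:Y\to X$. Comparing the localization triangles of $\omega_X$ and of $q^!\E$ gives a triangle
\[
i_*C_Y\xrightarrow{\mathrm{tr}_i}C_X\longrightarrow C_{X,U}:=\cofib\big((j_*\omega_U)\boxtimes\E\to j_*j^*q^!\E\big).
\]
In particular $C_X\simeq C_{X,U}$ when $Y$ is suave.
\end{num}

\begin{lm}\label{lm:modif}
Assume $(\mathrm S_{d-1})$. Let $\pi:X'\to X$ be proper, and an isomorphism over an open subscheme $U$ such that $X-U$ and its preimage have dimension less than $d$. Then $\mathrm{tr}_\pi$ is an isomorphism. In particular, $(\mathrm S_d)$ holds if all varieties of dimension $d$ are suave.
\end{lm}

\begin{proof}
Proper direct images commute with $-\boxtimes\E$, by base change and the projection formula. Hence $\pi_*C_{X',U}\to C_{X,U}$ is an isomorphism, and we conclude by \ref{num:basic}. For the last assertion, take for $X'$ the disjoint union of the irreducible components of a reduced scheme $X$.
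\end{proof}

\subsection{Alterations and transfers}\label{ss:transfer}

\begin{lm}\label{lm:transfer}
Assume $(\mathrm S_{d-1})$. Let $\pi:Y'\to Y$ be a proper morphism between varieties of dimension $d$, generically \'etale of degree $n$ prime to $p$. Then $C_Y$ is a retract of $\pi_*C_{Y'}$.
\end{lm}

\begin{proof}
First let $n$ be arbitrary. Choose a dense smooth open $j:U\to Y$ over which $\pi$ restricts to a finite \'etale map $\rho:U'\to U$. Consider the exact functor
\[
\Psi(A)=\cofib\big((j_*A)\boxtimes\E\to j_*(A\boxtimes\E)\big),\qquad A\in\SH(U).
\]
It commutes with direct sums. Since $U$, $U'$ and their complements are suave, \ref{num:basic} gives $C_Y\simeq\Psi(\omega_U)$ and $\pi_*C_{Y'}\simeq\Psi(\rho_*\rho^*\omega_U)$.

The unit and counit give an endomorphism $\un_U\to\rho_*\rho^*\un_U\simeq\rho_!\rho^!\un_U\to\un_U$. By Morel's theorem \cite{Mor}, its generic stalk is an element of $\mathrm{GW}(k(Y))$. This element has rank $n$, as one sees by splitting $\rho$. In positive characteristic, elements of rank zero are nilpotent. By continuity, the endomorphism is therefore invertible after inverting $n$ and shrinking $U$. So $C_Y[1/n]$ is a retract of $\pi_*C_{Y'}[1/n]$.

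By Temkin's theorem \cite[Theorem 1.2.5]{Tem}, every variety over $k$ has a projective separable alteration of $p$-power degree with smooth source. It follows that $C_Y[1/p]=0$, and likewise $C_{Y'}[1/p]=0$. Hence integers prime to $p$ act invertibly on both objects, which proves the lemma.
\end{proof}

\section{Localizing the defect at a valuation}\label{sec:val}

Here we prove the local-to-global principle. Section \ref{ss:split} shows that a first counterexample to suaveness is concentrated along a valuation. Section \ref{ss:ext} follows such a valuation through finite extensions, and Section \ref{ss:ruled} shows that it cannot be locally ruled.

\subsection{Splitting over the bad points}\label{ss:split}

\begin{num}\label{num:setup}
In Sections \ref{ss:split} and \ref{ss:ext} we assume that $(\mathrm S_{d-1})$ holds and $(\mathrm S_d)$ fails. We fix $(Z,\E)$ such that some variety of dimension $d$ has nonzero defect.

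For a point $y$ of a variety $Y$ of dimension $d$, let $C_y\in\SH(\Spec\kappa(y)\times Z)$ be the pullback of $C_Y$. It depends only on $\mathcal O_{Y,y}$. We call $y$ \emph{good} if $C_y=0$, and \emph{bad} otherwise. Let $r$ be the largest value of $\delta$ on the bad points of \emph{all} varieties of dimension $d$. Generic points are smooth, so $r<d$.

Let $V$ be a valuation ring of a function field $K$ of transcendence degree $d$, with $\delta(V)=r$. We call $V$ \emph{good} if it has a good center $y$ with $\delta(y)=r$ on some variety with function field $K$.
\end{num}

\begin{lm}\label{lm:split}
Let $\pi:Y'\to Y$ be a proper morphism between varieties of dimension $d$, and let $y\in Y$ with $\delta(y)=r$. The restriction of $C_{Y'}$ to the fiber over $y$ is the direct sum of the objects $i_{y'*}C_{y'}$, where $y'$ runs over the closed points of the fiber. Consequently
\[
y^*\pi_*C_{Y'}\simeq\bigoplus_{y'}\pi_{y'*}C_{y'},
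\]
where $\pi_{y'}:\Spec\kappa(y')\to\Spec\kappa(y)$ is the induced map. Each functor $\pi_{y'*}$ is conservative.
\end{lm}

\begin{proof}
Let $C$ be the restriction to the fiber. A point which is not closed in the fiber has $\delta>r$, so $C$ vanishes at that point. Hence $C$ vanishes on the punctured local scheme of the fiber at any closed point $y'$. The cofiber of $i_{y'}^!C\to i_{y'}^*C$ depends only on the restriction of $C$ to this punctured scheme, so it is zero. The map $\bigoplus i_{y'*}i_{y'}^!C\to C$ is then an isomorphism at every point, hence an isomorphism. The displayed formula follows by proper base change.

For the last assertion, the diagonal is a connected component of the reduced scheme underlying $\Spec(\kappa(y')\otimes_{\kappa(y)}\kappa(y'))$. So the identity functor is a direct summand of $\pi_{y'}^*\pi_{y'*}$.
\end{proof}

\begin{cor}\label{cor:up}
Let $Y'\to Y$ be a birational morphism of varieties of dimension $d$, sending $y'$ to $y$, with $\delta(y')=\delta(y)=r$. If $y$ is good, so is $y'$. In particular, a good valuation ring has a good center on all its sufficiently large finitely generated subalgebras.
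\end{cor}

\begin{proof}
Shrinking $Y$ and $Y'$ and taking a projective closure, we may assume that the morphism is proper. By Lemmas \ref{lm:modif} and \ref{lm:split}, $\pi_{y'*}C_{y'}$ is a direct summand of $C_y=0$.
\end{proof}

\begin{prop}\label{prop:badval}
Let $y$ be a bad point of a variety $Y$ of dimension $d$, with $\delta(y)=r$. There is a valuation ring $V$ of $k(Y)$ centered at $y$, with $\delta(V)=r$, which is not good.
\end{prop}

\begin{proof}
Choose a nonzero map $\sigma:A\to C_y$ with $A$ compact. Let $Y'\to Y$ be a proper birational morphism of varieties. By Lemmas \ref{lm:modif} and \ref{lm:split}, $\sigma$ has components $\sigma_{y'}:A\to\pi_{y'*}C_{y'}$. The set $\Sigma(Y')$ of points where $\sigma_{y'}\ne0$ is nonempty, and it is finite since $A$ is compact.

Let $\rho:Y''\to Y'$ be a further such morphism. On the fiber of $Y'$ over $y$, the isomorphism $\mathrm{tr}_\rho$ respects supports. It therefore identifies the summand at $y'$ with the sum of the summands at the points of $Y''$ above $y'$. So $\rho$ maps $\Sigma(Y'')$ onto $\Sigma(Y')$.

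A cofiltered limit of nonempty finite sets is nonempty, so we may choose compatible points $y'\in\Sigma(Y')$. The union $V$ of the rings $\mathcal O_{Y',y'}$ is a valuation ring, because each rational function becomes a morphism to $\PP^1$ on some $Y'$. Its residue field is algebraic over $\kappa(y)$. If $V$ had a good center with $\delta=r$ on some model, one of the rings $\mathcal O_{Y',y'}$ would dominate the local ring of that center. Then $y'$ would be good by Corollary \ref{cor:up}, whereas $\sigma_{y'}\neq0$.
\end{proof}

\subsection{Finite extensions}\label{ss:ext}

\begin{prop}\label{prop:ext}
Let $(K,V)$ be as in \ref{num:setup}, and let $(K',V')$ be a finite separable extension.
\begin{enumerate}
\item If the extension is unramified and $V$ is good, then $V'$ is good.
\item If the local degree is prime to $p$ and $V'$ is good, then $V$ is good.
\end{enumerate}
\end{prop}

\begin{proof}
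Suppose the extension is unramified. By (V1), $V'$ is a localization of $A_0\otimes_{B_0}V$, where $B_0\subset V$ is a finitely generated $k$-algebra with fraction field $K$ and $A_0$ is \'etale over $B_0$. Let $B$ run over the normal finitely generated algebras between $B_0$ and $V$. Then $V'$ is the filtered union of the local rings of $A_0\otimes_{B_0}B$ at the centers of $V'$. As the defect commutes with \'etale pullback, Corollary \ref{cor:up} gives (1). If moreover $\kappa(V')=\kappa(V)$, the two centers have the same residue field for $B$ large, and hence the same stalk. This proves (2) when $K'\subset K^h$.

For (2) in general, write $K'=K(\alpha)$. Let $K_2\subset K^h$ be generated over $K$ by the coefficients of the minimal polynomial of $\alpha$ over $K^h$. By the cases already treated, we may replace $K'/K$ by $K_2(\alpha)/K_2$. Now $[K':K]$ is prime to $p$, and $V'$ is the only extension of $V$.

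Choose $t_1,\dots,t_r\in V$ with algebraically independent residues. Choose $B'=k[b_1,\dots,b_m]\subset V'$ with fraction field $K'$, containing the $t_i$, on which the center $\mathfrak p$ of $V'$ is good. We may assume that $\mathfrak p$ is generated by some of the $b_i$. Since $V$ extends uniquely, the minimal polynomial of $b_i$ over $K$ has coefficients in $V$. If $b_i\in\mathfrak p$, its non-leading coefficients lie in the maximal ideal.

Let $B\subset V$ be a finitely generated algebra with fraction field $K$, containing these coefficients and the $t_i$, and let $y$ be the center of $V$ on $Y=\Spec B$. The variety $Y'=\Spec B[b_1,\dots,b_m]$ is finite over $Y$ and birational over $\Spec B'$. Let $y'\in Y'$ lie over $y$. Its image in $\Spec B'$ contains $\mathfrak p$, and has $\delta\ge r$ because of the $t_i$. So this image is $\mathfrak p$, and $y'$ is good by Corollary \ref{cor:up}. As this holds for every $y'$ over $y$, Lemmas \ref{lm:split} and \ref{lm:transfer} give $C_y=0$.
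\end{proof}

\subsection{Locally ruled valuations}\label{ss:ruled}

\begin{df}\label{df:ruled}
A valuation ring $V$ of a function field $K$ is \emph{locally ruled} if there are a finite separable extension $(K',V')$ of local degree prime to $p$, a subfield $k\subset K_1\subset K'$, and an element $u\in K'$ transcendental over $K_1$, such that:
\begin{enumerate}
\item[(a)] $K'$ is a finite unramified extension of $K_1(u)$;
\item[(b)] $\delta(V'\cap K_1)=\delta(V)$.
\end{enumerate}
We write $(\mathrm R_d)$ for the assertion that every nontrivial valuation of a function field of transcendence degree at most $d$ over $k$ is locally ruled.
\end{df}

\begin{ex}\label{ex:lu}
Let $V$ be nontrivial, with a regular center $y$ on a model $Y$ of dimension $d$, and suppose $\delta(y)=\delta(V)=r$. Lift a separating transcendence basis of $\kappa(y)$ to $t_1,\dots,t_r$, and choose regular parameters $x_1,\dots,x_{d-r}$. The map $(t,x):Y\dashrightarrow\mathbf A^d$ is \'etale at $y$. So $V$ is locally ruled, with $K'=K$, $u=x_1$ and $K_1=k(t,x_2,\dots,x_{d-r})$.

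Thus local uniformization in dimensions at most $d$ implies $(\mathrm R_d)$. One needs neither a cofinal system of regular models nor any normal crossings condition. Such a center exists for Abhyankar valuations \cite{KK}, and for valuations with $\delta(V)\ge d-3$ by resolution of excellent threefolds \cite{CP}.
\end{ex}

\begin{thm}\label{thm:main}
For every perfect field $k$ of positive characteristic, $(\mathrm R_d)$ implies $(\mathrm S_d)$.
\end{thm}

\begin{proof}
By induction we may assume $(\mathrm S_{d-1})$. If $(\mathrm S_d)$ fails, we are in the situation of \ref{num:setup}. Proposition \ref{prop:badval} gives a valuation ring $V$ with $\delta(V)=r<d$ which is not good. It is nontrivial, so we may choose $K'$, $V'$, $K_1$ and $u$ as in Definition \ref{df:ruled}.

By (b), the field $K_1$ has a model $Y_1$ on which $V'\cap K_1$ has a center with $\delta=r$. Then $V'\cap K_1(u)$ has a center with $\delta=r$ on $Y_1\times\PP^1$. This variety is smooth over $Y_1$, which has dimension $d-1$, so it is suave. Hence $V'\cap K_1(u)$ is good. By the two parts of Proposition \ref{prop:ext}, $V'$ is good, and then so is $V$. This is a contradiction.
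\end{proof}

The argument also gives an unconditional statement about fourfolds.

\begin{cor}
In every characteristic, a variety of dimension four is suave if it is birational to a smooth proper variety or to a product $Y_1\times\PP^1$.
\end{cor}

\begin{proof}
By Example \ref{ex:lu}, $(\mathrm S_3)$ holds. Suppose that the variety has a nonzero defect. Nontrivial valuations with $\delta\geq1$ on fourfolds are locally ruled, so the preceding proof shows that $r=0$. Proposition \ref{prop:badval} then gives a valuation of its function field which is not good. But this field has a proper suave model, on which every valuation has a good center.
\end{proof}

\section{Ruling valuations in large characteristic}\label{sec:large}

We now prove $(\mathrm R_d)$ for $p>\beta(d)$, where
\[
\beta(d)=\big(\varepsilon^{-d}+(d+2)\varepsilon^{1-d}\big)\,d!,
\]
with $\varepsilon=1$ if $k$ is algebraically closed and $\varepsilon=1/2$ otherwise. These are the two bounds of Theorem \ref{i:large}. Section \ref{ss:alb} finds, along a given valuation, a projection whose degree and branch locus are both smaller than $p$. Section \ref{ss:jung} converts such a projection into a ruling.

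\subsection{Projections with small branching}\label{ss:alb}

\begin{prop}\label{prop:alb}
Suppose that $k$ is infinite and is algebraically closed in a function field $K$ of transcendence degree $d\ge2$, and that $p>\beta(d)$. Let $V_0$ be a valuation ring of $K$ with $\delta(V_0)=0$, and let $t_1,\dots,t_r\in V_0$. There is a normal projective model $Y$ of $K$, on which the center $y$ of $V_0$ has the following properties.
\begin{enumerate}
\item The $t_i$ belong to $\mathcal O_{Y,y}$.
\item Let $R$ be the henselization of $Y_{\bar k}$ at a point above $y$. There are $x_1,\dots,x_d\in\m_y$ such that $R$ is finite of degree less than $p$ over the henselization $Q$ of $\bar k[x_1,\dots,x_d]$ at the origin, and is \'etale over $Q[1/g]$ for some $g\in Q$ of order less than $p$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: a flag of linear systems.}
Let $X$ be a normal projective model of $K$ with a very ample divisor $A$. For $n$ large, put $L=nA$, $W=H^0(X,L)\subset K$ and $N=\dim W$. Then $L^d=d!\,N+O(n^{d-1})$. The values of $V_0$ filter $W$ by subspaces $W=W_0\supsetneq W_1\supsetneq\cdots$. Put $c_a=\dim W_a/W_{a+1}$.

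The system $W_a$ defines a rational map $\varphi_a$ to a projective space. The center of $V_0$ on that space is a closed point $z$, and $W_{a+1}$ is the space of linear forms vanishing at $z$. The geometric points of $z$ therefore span a linear space of dimension $c_a-1$. Choose $c_a$ of them, say $z_1,z_2,\dots$, which are linearly independent.

Let $J_a\subset\Omega^d_{K/k}$ be the $k$-span of the Wronskians
\[
\sum_i(-1)^is_i\,ds_0\wedge\cdots\widehat{ds_i}\cdots\wedge ds_d
=s_0^{d+1}\,d(s_1/s_0)\wedge\dots\wedge d(s_d/s_0),\qquad s_i\in W_a.
\]
It is nonzero exactly when $\varphi_a$ is generically \'etale onto its image.

Fix a normal projective modification $\tilde X\to X$ on which all the nonzero systems $W_a$ and $J_a$ define morphisms, and on which the fibers $\varphi_a^{-1}(z)$ are Cartier divisors whenever $\varphi_a$ is nonconstant. Intersection numbers are computed on $\tilde X_{\bar k}$. Put
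\[
H_a=-\min_{s\in W_a}\dv(s),\qquad B_a=\min_{w\in J_a}\dv(w).
\]
The $H_a$ are base point free and decreasing, and $H_0$ is the pullback of $L$. For $J_a\neq0$, the divisors $\dv(w)-B_a$ form a base point free system; let $M_a$ be a general member. We have
\[
0\le B_a+(d+1)H_a\le B_a+(d+1)H_0 .
\]
Let $D_a$ be the reduced support of the right-hand side. Since $M_a-M_{a+1}\sim B_{a+1}-B_a\ge D_{a+1}-D_a$, the divisor
\begin{equation}\label{eq:eff}
(M_a+D_a)-(M_{a+1}+D_{a+1})
\end{equation}
is linearly equivalent to an effective one. Put $\Phi_a=(M_a+D_a)\cdot H_a^{d-1}$. Then
\[
\Phi_0\le(K_X+(d+1)L)\cdot L^{d-1}=(d+1)L^d+O(n^{d-1}).
\]

\emph{Step 2: the cost of one projection.}
Fix $a$ with $\varphi=\varphi_a$ generically finite, and write $H=H_a$, $H'=H_{a+1}$, $c=c_a$. Let $E_i=\varphi^{-1}(z_i)$ and $E=\sum E_i$. Recall from \cite[\S 4.3]{Ful} that
\[
e_a:=\mult_{z_i}\varphi_*[\tilde X]=E_i\cdot(-E_i)^{d-1},\qquad
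\mult_{z_i}\varphi_*[G]=G\cdot E_i\cdot(-E_i)^{d-2}
\]
for every prime divisor $G\not\subset E_i$. If $J_a\ne0$, put $\mu_a=\mult_{z_i}\varphi_*(M_a+D_a)$. The numbers $e_a$ and $\mu_a$ are the same at all geometric points of $z$.

The $\mathbf Q$-divisor $P=H-\varepsilon E$ is nef. Indeed, linearly independent points are cut out by quadrics, and $c=1$ when $k$ is algebraically closed. Moreover $H'\le P\le H$. Put $\Delta_a=H^d-H'^d$, where the last term is read as zero if $W_{a+1}=0$. Then
\begin{equation}\label{eq:deg}
\Delta_a\ge H^d-P^d=\varepsilon^dc_ae_a .
\end{equation}

Suppose $J_a\ne0$, and let $G$ be a component of $M_a+D_a$. Put $m(G)=\varepsilon^{d-1}\sum_i\mult_{z_i}\varphi_*[G]$. If $G\not\subset E$, then $G\cdot H^{d-1}-m(G)=G\cdot P^{d-1}\ge0$. If $G\subset E$, then $G\cdot H^{d-1}=m(G)=0$. In particular $\Phi_a\ge\varepsilon^{d-1}c_a\mu_a$.

Suppose also $J_{a+1}\ne0$. If $G$ is not a component of $H-H'$, then
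\[
G\cdot H'^{d-1}\le G\cdot P^{d-1}=G\cdot H^{d-1}-m(G).
\]
The remaining $G$ are components of the reduced divisor $D_a$. The sum of their numbers $G\cdot H'^{d-1}$ is at most $(H-H')\cdot H'^{d-1}\le\Delta_a$. Together with \eqref{eq:eff}, this gives
\begin{equation}\label{eq:ram}
\Phi_{a+1}\le(M_a+D_a)\cdot H'^{d-1}\le\Phi_a-\varepsilon^{d-1}c_a\mu_a+\Delta_a .
\end{equation}

\emph{Step 3: counting.}
The indices with $\varphi_a$ generically finite form an initial segment, and so do those with $J_a\ne0$. Summing \eqref{eq:deg} and \eqref{eq:ram} over these segments, we get
\[
\sum c_ae_a\le\varepsilon^{-d}L^d,\qquad
\sum c_a\mu_a\le\varepsilon^{1-d}(d+2)L^d+O(n^{d-1}).
\]
So the two sums add up to at most $\beta(d)N+O(n^{d-1})$.

Let $W^-=\{s\in W\mid t_is\in W\text{ for all }i\}$. Call $a$ \emph{admissible} if $\varphi_a$ is generically finite and $W^-$ meets $W_a-W_{a+1}$. We claim that the $c_a$ with $a$ admissible add up to $N-O(n^{d-1})$. The subspace $W^-$ has codimension $O(n^{d-1})$, because the poles of the $t_i$ are bounded by a fixed Cartier divisor. This codimension bounds the sum of the $c_a$ for which the second condition fails. If the image of $\varphi_a$ has dimension $m<d$, its degree is at least $\dim W_a-m$ and at most $H_a^m\cdot A^{d-m}\le n^mA^d$. So $\dim W_a=O(n^{d-1})$, and the claim follows.

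Since $p>\beta(d)$, for $n$ large there is an admissible $a$ such that $e_a<p$, and such that $\mu_a<p$ if $J_a\ne0$. The degree of $\varphi_a$ onto its image is at most $e_a$. So $\varphi_a$ is separable, and indeed $J_a\ne0$.

\emph{Step 4: the local projection.}
Fix this $a$, and let $Y$ be the normalization of the image of $\varphi_a$ in $K$. If $s\in W^-$ lies in $W_a-W_{a+1}$, then $t_is\in W_a$. So $t_i=(t_is)/s$ is regular at $z$, which proves (1).

We may assume that the closed point of $R$ lies over $z_1$. Choose $x_1,\dots,x_d$ general in a finite-dimensional $k$-subspace of $\m_z$ which maps onto $\m_z/\m_z^2$. Since $\dim E_1=d-1$, they generate the ideal of $E_1$ near $E_1$. Thus they generate a reduction of $\m_zR$, and $R$ is finite over $Q$ of degree $e(\m_zR)\le e_a<p$.

Let $s_0\in W_a$ be nonzero at $z$. The form $\xi=dx_1\wedge\dots\wedge dx_d$ is a combination of forms $w/s_0^{d+1}$ with $w\in J_a$, with coefficients regular at $z$. Near $E_1$ we therefore have
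\[
\dv(\xi)=B_a+(d+1)H_a+\Pi,
\]
where $\Pi$ is the zero locus of a section of $\mathcal O(M_a)$. The restriction of this section to the reduced scheme of $E_1$ is that of the Wronskian of $s_0$ and the linear parts of the $x_i$ at $z_1$. Up to a scalar, every Wronskian of linear forms which do not all vanish at $z_1$ restricts to a section of this kind, and such Wronskians span $J_a\otimes\bar k$. For general $x_i$, the section is thus nonzero on each component of $E_1$. It follows that $\Pi$ is a divisor, and that the multiplicity of $\varphi_*(\Pi+D_a)$ at $z_1$ is $\mu_a$.

A prime divisor $G$ of $\Spec R$ along which $R/Q$ ramifies is a branch of the image of $\Pi+D_a$. Its image in $\Spec Q$ has multiplicity at most $e((x),G)=e(\m_z,G)$. So the union of these images has an equation $g$ of order at most $\mu_a<p$. By Zariski--Nagata purity, $R$ is \'etale over $Q[1/g]$.
\end{proof}

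\subsection{From a projection to a ruling}\label{ss:jung}

\begin{thm}\label{thm:large}
If $p>\beta(d)$, then $(\mathrm R_d)$ holds.
\end{thm}

\begin{proof}
\emph{Step 1: reductions.}
The function $\beta$ is increasing, and curves are covered by Example \ref{ex:lu}. So let $V$ be a valuation ring of a function field $K$ of transcendence degree $d\ge2$, with $r=\delta(V)<d$. We may replace $k$ by its algebraic closure in $K$. If $k$ is finite, we may also extend scalars to the union of its extensions of degree prime to $p$. Indeed, the data of Definition \ref{df:ruled} descend to a finite stage, and constant extensions are unramified. Thus we assume that $k$ is infinite.

Lift a transcendence basis of $\kappa(V)$ to $t_1,\dots,t_r\in V$. Composing with a valuation of $\kappa(V)$, we find a valuation ring $V_0\subset V$ containing the $t_i$, with $\delta(V_0)=0$. Extend these rings to valuation rings $\bar V_0\subset\bar V$ of an algebraic closure $\bar K$. All subfields of $\bar K$ will carry the valuation $v$ of $\bar V$.

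Apply Proposition \ref{prop:alb} at the geometric point defined by $\bar V_0$. We obtain $Q\subset R\subset\bar V_0$ and $g\in Q$. Put
\[
K_0=k(x_1,\dots,x_d),\qquad F=k(x_2,\dots,x_d),
\]
and let $Q_1\subset Q$ be the henselization of $\bar k[x_2,\dots,x_d]$ at the origin. The center of $V$ on $Y$ has dimension $r$ and specializes to $y$, where $(x_1,\dots,x_d)$ is quasi-finite. So its center on $\mathbf A^d$ has dimension $r\le d-1$. After a general linear change of the $x_i$ over $k$, we therefore have $\delta(V\cap F)=r$. We may also assume, by Weierstrass preparation, that $g$ is a monic polynomial in $Q_1[x_1]$ of degree less than $p$.

By (V1), $\Frac Q\subset K_0^u$ and $\Frac Q_1\subset F^u$. Hence $[KK_0^u:K_0^u]<p$. By (V2), $K\subset K_0^t$, and the roots $\theta_i$ of $g$ lie in $F^t$.

Let $\Lambda=v(\bar F^\times)$, and choose $\pi_1,\dots,\pi_s\in F^\times$ whose values form a rational basis of $\Lambda$. We claim that there is $\theta\in K^h$, algebraic over $F$, such that
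\begin{equation}\label{eq:claim}
K\subset M^u,\qquad M=F\big(\theta,\pi_1^{1/m},\dots,\pi_s^{1/m}\big)\big((x_1-\theta)^{1/m}\big)
\end{equation}
for some $m$ prime to $p$.

This suffices. The field $M^u$ does not depend on the choice of the roots. A polynomial of degree $m$ has an irreducible factor of degree prime to $p$, so we may choose the roots successively with $[K^hM:K^h]$ prime to $p$. Then $K'=KM$, $K_1=F(\theta,\pi_i^{1/m})$ and $u=(x_1-\theta)^{1/m}$ satisfy Definition \ref{df:ruled}.

If $v(K^\times)\subset\Lambda$, then \eqref{eq:claim} holds with $\theta=0$, by (V3). Two cases remain.

\emph{Step 2: some root $\theta_1$ has $\gamma=v(x_1-\theta_1)\notin\Lambda$.}
The field $F_1=K^h\cap F^t$ contains $F^h$, so it is henselian. Let $F_2\subset F^t$ be the Galois closure of $F_1(\theta_1)$ over $F_1$. Each $\sigma\in\mathrm{Gal}(F_2/F_1)$ extends to an automorphism over $K^h$, which preserves $v$. So $v(x_1-\sigma\theta_1)=\gamma$, and $v(\sigma\theta_1-\theta_1)\geq\gamma$. This inequality is strict since $\gamma\notin\Lambda$.

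As $F_2/F_1$ is tame, there is $\lambda\in F_2$ with $v(\lambda)\ge0$ and trace $1$. Put $\theta=\mathrm{Tr}(\lambda\theta_1)\in K^h$. Then $\theta-\theta_1=\sum_\sigma\sigma(\lambda)(\sigma\theta_1-\theta_1)$ has value greater than $\gamma$. Hence $v(x_1-\theta)=\gamma$. By Abhyankar's inequality, $\gamma$ and the $v(\pi_i)$ form a rational basis of the value group of $K_0(\theta)$. Now \eqref{eq:claim} follows from (V3).

\emph{Step 3: $v(K^\times)\not\subset\Lambda$, and $v(x_1-\theta_i)\in\Lambda$ for all $i$.}
Since $K$ is algebraic over $F(x_1)$, there is $b\in\bar F$ with $\gamma=v(x_1-b)\notin\Lambda$. As $v(x_1)\ge0$, we have $\gamma>0$, and $b$ lies in $O=\bar V\cap\bar F$. The hypothesis on the roots forces $v(\theta_i-b)<\gamma$ for all $i$. Among $1$ and the $\theta_i-b$, choose an element $c$ of maximal value, and put $w=(x_1-b)/c$. Then $v(w)>0$.

Let $T\subset\bar V$ be the henselization of $O[w]$ at $(\m_O,w)$. It is strictly henselian and contains $\bar k[x_1,\dots,x_d]$, so it contains $Q$. The factorization
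\[
x_1-\theta_i=(b-\theta_i)\Big(1-\frac{c}{\theta_i-b}\,w\Big)
\]
shows that $g$ is a unit of $T_\eta=T\otimes_O\bar F$. So $R\otimes_QT_\eta$ is finite \'etale over $T_\eta$, of degree less than $p$. Its monodromy group has order prime to $p$.

Now $\Spec T_\eta$ is a geometric fiber of a strict localization of the smooth morphism $\mathbf A^1_O\to\Spec O$. By local $1$-asphericity of smooth morphisms \cite[XV, Th\'eor\`eme 2.1]{SGA4}, its torsors under finite groups of order prime to $p$ are trivial. The cover therefore splits, and $R\subset T_\eta$ inside $\bar K$. By (V1), we obtain $K\subset\bar F(x_1)^u$.

Put $\Omega=F^t(x_1)^u$. The extension $\bar F(x_1)^u=\Omega\bar F$ of $\Omega$ is normal with pro-$p$ Galois group, by (V2). So its finite subextensions have $p$-power degree. Since $[K\Omega:\Omega]<p$, we get $K\subset\Omega$. Applying (V3) to $F$ gives \eqref{eq:claim} with $\theta=0$.
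\end{proof}

\section{Applications}\label{sec:app}

It remains to extract duality and finiteness from suaveness, which is formal. Section \ref{ss:dual} does this and completes the proof of Theorem \ref{i:main}. Section \ref{ss:leray} returns to the homotopy Leray spectral sequence.

\subsection{Duality and finiteness}\label{ss:dual}

\begin{num}
For a $k$-scheme $B$, let $\SH_{\le d}(B)$ be the thick subcategory generated by the Tate twists of the objects $f_!\un_X$, where $f:X\to B$ and $\dim X\le d$. By compactification, proper morphisms $f$ suffice. If $X$ is smooth of dimension at most $d$, then $f_!\omega_X$ lies in $\SH_{\le d}(B)$: stratify $X$ so that its tangent bundle is trivial on each stratum. We write $\mathbb D=\uHom(-,\omega_B)$.
\end{num}

\begin{thm}\label{thm:duality}
Assume $(\mathrm S_d)$, and let $A\in\SH_{\le d}(B)$.
\begin{enumerate}
\item For every $k$-scheme $Z$ and $\E\in\SH(Z)$, the canonical map
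\[
\mathbb DA\boxtimes\E\longrightarrow\uHom(\mathrm{pr}_1^*A,\mathrm{pr}_2^!\E)
\]
is an isomorphism.
\item The object $\mathbb DA$ is constructible, and $A\to\mathbb D\mathbb DA$ is an isomorphism.
\item If $B=\Spec k$, then $A$ is dualizable.
\end{enumerate}
In particular, $f_*\omega_X$ is constructible for every $f:X\to B$ with $\dim X\le d$. If $X$ is also smooth, then $f_*\un_X$ is constructible and $\Sigma^\infty X_+$ is dualizable in $\SH(k)$.
\end{thm}

\begin{proof}
For $A=f_*\un_X$ with $f$ proper, the map in (1) is $f_*\gamma_X$. This proves (1). Taking $B=Z=\Spec k$ gives (3).

For (2) we use the following facts about six-functor formalisms \cite[\S 4.4]{HM}. If the map in (1) is invertible for $(Z,\E)=(B,A)$, then $A$ is a suave object \cite[Lemma 4.4.5]{HM}. In that case $\mathbb DA$ is suave, $A\simeq\mathbb D\mathbb DA$, and (1) holds with $\mathbb DA$ in place of $A$. Taking sections supported on the diagonal $\Delta$ of $B$, we get
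\[
\Hom(\mathbb DA,\E)\simeq\Hom(\Delta_*\un,A\boxtimes\E),\qquad\E\in\SH(B).
\]
Since $\Delta_*\un$ is compact, the right-hand side commutes with direct sums in $\E$. So $\mathbb DA$ is compact.

The last assertions follow from $\mathbb Df_!\un_X=f_*\omega_X$ and, for $X$ smooth, from $\mathbb Df_!\omega_X=f_*\un_X$ and $\Sigma^\infty X_+=a_!\omega_X$.
\end{proof}

Monoidal functors preserve dualizable objects. So the motive of a smooth scheme of dimension at most $d$ is then dualizable in Voevodsky's category $\mathrm{DM}(k,\mathbf Z)$ as well.

\begin{cor}\label{cor:six}
Assume $(\mathrm R_d)$ for all $d$. Then every constructible object of $\SH(k)$ is dualizable. For every $k$-scheme $B$, the functor $\mathbb D$ is an anti-equivalence of the category of constructible objects of $\SH(B)$. The six operations preserve constructible objects.
\end{cor}

\begin{proof}
Every constructible object lies in some $\SH_{\le d}(B)$, so the first two assertions follow from Theorems \ref{thm:main} and \ref{thm:duality}. The operations $f^*$, $f_!$ and $\otimes$ always preserve constructible objects. On such objects, biduality gives $f_*=\mathbb Df_!\mathbb D$, $f^!=\mathbb Df^*\mathbb D$ and $\uHom(A,A')=\mathbb D(A\otimes\mathbb DA')$.
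\end{proof}

\begin{rem}
One cannot drop the assumption that $k$ is perfect, even for $d=0$. Let $a:\Spec F'\to\Spec F$ be given by $F=\mathbf F_p(t)$ and $F'=F(t^{1/p})$. By nil-invariance, $a_*\un$ is a nonzero idempotent algebra. If it were dualizable, it would be a direct factor of $\un$, hence equal to $\un$ because $\mathrm{GW}(F)$ has no nontrivial idempotent. Motivic cohomology in bidegree $(1,1)$ would then give $F^\times=F'^\times$.
\end{rem}

\subsection{Simple spectra and the homotopy Leray spectral sequence}\label{ss:leray}

In \cite{ADN}, the role of trivial local systems is played by the \emph{$k$-simple} spectra, that is, those of the form $\E^!_X=a^!\E$ with $\E\in\SH(k)$. Their spectral sequence is built from $f_*\E^!_X$. Our results show that the dependence of this object on $\E$ is governed by one constructible spectrum, with no prime inverted.

\begin{cor}
Assume $(\mathrm R_d)$, for example that $p>\beta(d)$. Let $f:X\to B$ be a morphism of $k$-schemes with $\dim X\le d$, neither smooth nor proper in general. For every $\E\in\SH(k)$, with pullbacks $\E_X$ and $\E_B$, there are natural isomorphisms
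\[
\E^!_X\simeq\omega_X\otimes\E_X,\qquad f_*\E^!_X\simeq f_*\omega_X\otimes\E_B,
\]
and the objects $\omega_X$ and $f_*\omega_X$ are constructible. In particular, $f_*\E^!_X$ is constructible whenever $\E$ is.
\end{cor}

\begin{proof}
Apply Theorem \ref{thm:duality} with $Z=\Spec k$, first to $A=\un_X$ on $X$ and then to $A=f_!\un_X$ on $B$.
\end{proof}

\end{document}
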